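\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\def\rn{\mathbb R}
\def\cn{\mathbb C}
\def\SU{\mathbf{SU}(2)}
\def\SL{\mathbf{SL}_2(\cn)}
\def\PSL{\mathbf{PSL}_2(\cn)}
\def\su{\mathfrak{su}(2)}
\def\slc{\mathfrak{sl}_2(\cn)}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Algebraic surfaces of constant mean curvature]
{Algebraic surfaces of constant mean curvature\\
in the three-sphere and its non-compact dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed algebraic surface of constant mean curvature,
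immersed in a three-dimensional space form, has non-negative Euler
characteristic. In particular, Lawson's minimal surfaces of higher genus
are transcendental. We also show that the equator and the Clifford torus
are the only closed embedded algebraic minimal surfaces in $S^3$.
\end{abstract}

\maketitle

\section{Introduction}

The simplest minimal surfaces in the round sphere $S^3$ are cut out by
polynomials. The systematic study of such algebraic minimal submanifolds,
and the problem of determining them, go back to Hsiang \cite{Hsi}. In
\cite{Law} Lawson found the algebraic minimal tori and Klein bottles
$$\{(z,w)\in S^3\subset\cn^2\ |\ \operatorname{Im}(z^k\bar w^l)=0\},$$
the Clifford torus being the case $k=l=1$. In the same paper he constructed
closed embedded minimal surfaces of every genus by solving Plateau problems.
Many more have been obtained since, see for example
\cite{Kar-Pin-Ste,Kap-Yan}, but no equation has been found for any example
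of genus at least two.

The known results on algebraicity concern low degree or continuous symmetry.
The algebraic minimal surfaces of degree two were determined in \cite{Law},
and those of degree three by Perdomo \cite{Per}. Transcendental minimal tori
occur among the equivariant surfaces of Hsiang and Lawson \cite{Hsi-Law}.
In Euclidean space, Barbosa and do Carmo \cite{Bar-Car} showed that a regular
algebraic surface of non-zero constant mean curvature is a sphere or a
cylinder. That result concerns embedded surfaces and does not cover the closed
immersed ones of Kapouleas \cite{Kap}. To the best of our knowledge, the
following has remained open, even for Lawson's surface of genus two.

\begin{problem}\label{prob}
Can a closed minimal surface of genus at least two in $S^3$ be algebraic?
Is there a closed embedded algebraic minimal surface in $S^3$ other than the
equator and the Clifford torus?
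\end{problem}

We answer both questions in the negative. Theorem \ref{theo:closed} says that
a closed algebraic surface $M$ of constant mean curvature, immersed in $S^3$,
$\rn^3$ or $H^3$, satisfies
$$\chi(M)\ge 0.$$
In Theorem \ref{theo:local} we allow arbitrary singularities: every connected
piece of an algebraic surface of constant mean curvature in $S^3$ lies in a
round sphere or in a closed immersed torus. Theorem \ref{theo:embedded} shows
that the closed embedded ones are exactly the round spheres and the products
$$S^1(a)\times S^1(\sqrt{1-a^2}).$$
We do not determine which of the non-embedded tori are algebraic. The
restriction on the genus is special to codimension one, since Bryant's
superminimal surfaces in $S^4$ are algebraic and occur in every genus
\cite{Bry}.

Our starting point is the idea behind the duality theorem of Gudmundsson and
Svensson \cite{Gud-Sve}. They extend a real analytic solution holomorphically
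to the complexification, where it still satisfies its equations, and then study
it away from the original real form. We apply this to the zero curvature form
of the constant mean curvature equation. In general such an extension exists
only near the real points. For an algebraic surface it exists on a whole
quasi-projective variety, so the holonomy of the surface extends to the
fundamental group of that variety. The theorems of Corlette and Simpson
\cite{Cor-Sim} and of Loray, Pereira and Touzet \cite{Lor-Per-Tou} then force
the holonomy to come from an algebraic curve. Complex conjugation makes this
curve real, and so the surface is mapped into a circle. This is incompatible
with the size of the holonomy in higher genus.

Manifolds are assumed to be connected. Surfaces of constant mean curvature are
real analytic, and we use this without further comment.

\section{The Model Spaces}

In this section we describe the ambient spaces and recall the family of flat
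connections attached to a surface of constant mean curvature. The construction
is classical, see \cite{Hit,Bob}.

For $c=1,0,-1$ let $N$ be the unit sphere $S^3=\SU$ in $\rn^4$, the space
$\rn^3$, or the upper half-space $H^3=\{y_3>0\}$, with its metric of constant
curvature $c$.

\begin{definition}
An immersion $x:M\to N$ of a surface is said to be \emph{algebraic} if some
real polynomial vanishes on $x(M)$ without vanishing identically on $N$.
\end{definition}

Each model has a global orthonormal frame with rational coefficients: the
left-invariant frame, the standard frame, and the frame
$y_3\,\partial/\partial y_k$, respectively. Identify $\rn^3$ with $\su$ so that
$[a,b]=2\,a\times b$. The dual coframe is then an $\su$-valued $1$-form
$\theta$, and the Levi-Civita connection is $d+[\omega,\cdot\,]$ for another
such form $\omega$. Both are rational and regular on $N$, and
\begin{equation}\label{eq:structure}
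d\theta+[\omega\wedge\theta]=0,\qquad
d\omega+\omega\wedge\omega=-\frac c4\,\theta\wedge\theta .
\end{equation}
On $S^3$ we have $\theta=y^{-1}dy$ and $\omega=\theta/2$. A bar on an element
of $\slc$ or $\SL$ denotes conjugation with respect to the real form $\su$ or
$\SU$.

Let $M$ be a Riemann surface and $x:M\to N$ a conformal immersion. Put
$\alpha=x^*\theta$, write $\omega$ also for $x^*\omega$, and let
$\nu:M\to\su$ be the oriented unit normal expressed in the frame. Then
$$*\alpha=-\nu\times\alpha,\qquad \alpha\wedge\alpha=2\nu\,\mathrm{vol},$$
and $x$ has constant mean curvature $H$ if and only if
\begin{equation}\label{eq:cmc}
d{*\alpha}+[\omega\wedge *\alpha]=H\,\alpha\wedge\alpha .
\end{equation}

\begin{definition}
A smooth, non-constant, weakly conformal solution of \eqref{eq:cmc} is called a
\emph{branched immersion} of constant mean curvature. We call it \emph{simple}
if there is no local coordinate $z$, centred at a point of $M$, and no root of
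unity $\epsilon\ne1$ such that $x(\epsilon z)=x(z)$.
\end{definition}

From now on we assume that $H^2+c>0$. This is automatic for closed surfaces: if
$c\le0$, compare $M$ with a circumscribed geodesic sphere. Put
$r=\frac12\sqrt{H^2+c}$ and
$$\nabla=d+\omega-\frac H2\,{*\alpha},\qquad
\Phi=\frac r2\,(\alpha+i\,{*\alpha}).$$
The form $\Phi$ has type $(1,0)$ and vanishes exactly at the branch points. For
$\lambda\in\cn^*$ define a connection on the trivial $\SL$-bundle by
$$\nabla^\lambda=\nabla+\lambda^{-1}\Phi+\lambda\bar\Phi .$$

\begin{lemma}\label{lemm:family}
Let $x:M\to N$ be a branched immersion of constant mean curvature.
\begin{enumerate}
\item[i.] Each $\nabla^\lambda$ is flat, and $\Phi$ is holomorphic for the
$(0,1)$-part $\nabla''$ of $\nabla$.
\item[ii.] If $|\lambda|=1$, then the connection form of $\nabla^\lambda$ is
$\omega+s\alpha+t\,{*\alpha}$ with real constants $s,t$.
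\item[iii.] There is a $\lambda_0\in\cn^*$ for which $\nabla^{\lambda_0}$ has
trivial holonomy.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $*\alpha\wedge*\alpha=\alpha\wedge\alpha$ and
$[\alpha\wedge*\alpha]=0$. By \eqref{eq:structure} and \eqref{eq:cmc}, the
curvature of $d+\omega+s\alpha+t\,{*\alpha}$ is therefore
$$\bigl(s^2+(t+H/2)^2-r^2\bigr)\,\alpha\wedge\alpha .$$
The connection $\nabla^\lambda$ corresponds to
$$s=\frac r2(\lambda^{-1}+\lambda),\qquad
t+\frac H2=\frac{ir}2(\lambda^{-1}-\lambda),$$
which parametrizes the complex conic $s^2+(t+H/2)^2=r^2$. This gives flatness
and ii. The vanishing of the coefficient of $\lambda^{-1}$ in the curvature says
that $\Phi$ is holomorphic.

The conic contains the point $(\sqrt c/2,0)$. The corresponding connection is
the pull-back of $d+\omega+\frac{\sqrt c}2\theta$, which is flat on the simply
connected space $N$. This proves iii.
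\end{proof}

We denote the holonomy representation of $\nabla^\lambda$ by
$$\rho_\lambda:\pi_1(M)\to\SL .$$
It depends holomorphically on $\lambda$ and has values in $\SU$ when
$|\lambda|=1$.

\section{The Holonomy}

We shall now show that the holonomy is large when the genus is at least two.
The generic irreducibility of $\rho_\lambda$ is due to Heller \cite{Hel}, see
also \cite{Ger-Hel-Ped}. We include a proof of the version that we need. It uses
the formal Killing fields familiar from \cite{Pin-Ste}.

\begin{lemma}\label{lemm:discrete}
Let $M$ be a closed Riemann surface of genus at least two. Let $x$ be either an
immersion into $N$ or a simple branched immersion into $S^3$, of constant mean
curvature. Then the set of $\lambda\in\cn^*$ for which $\Ad\rho_\lambda$ fixes a
non-zero vector is discrete.
\end{lemma}

\begin{proof}
The set is defined by the vanishing of minors which are holomorphic in
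$\lambda$. Assume that it is not discrete. Then it is all of $\cn^*$, so for
every $\lambda\ne0$ the operator
$$T_\lambda\xi=\bigl(\nabla''\xi+\lambda[\bar\Phi,\xi],\
\lambda\nabla'\xi+[\Phi,\xi]\bigr)$$
has a non-trivial kernel on $W^{1,2}(M,\slc)$.

The first component of $T_0$ is elliptic. Hence $T_0$ has a finite dimensional
kernel $E$ and closed range in $L^2$. For small $\lambda$, the solutions of
$T_\lambda\xi\perp\operatorname{im}T_0$ are the elements $L_\lambda e$ with
$e\in E$. Here $L_\lambda$ is linear, depends holomorphically on $\lambda$, and
$L_0$ is the inclusion. The maps $T_\lambda L_\lambda$ are not injective on $E$,
so Cramer's rule gives a holomorphic curve $e(\lambda)\not\equiv0$ in their
kernels. After division by a power of $\lambda$ we obtain a series
$$\xi=\xi_0+\lambda\xi_1+\lambda^2\xi_2+\cdots,\qquad \xi_0\not\equiv0,$$
with $T_\lambda\xi=0$. With the convention $\xi_{-1}=0$, this means that
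\begin{equation}\label{eq:recursion}
\nabla''\xi_k=-[\bar\Phi,\xi_{k-1}],\qquad
\nabla'\xi_{k-1}=-[\Phi,\xi_{k}]\qquad(k\ge0).
\end{equation}
By elliptic regularity all the $\xi_k$ are real analytic.

For $k=0$ we see that $\xi_0$ is holomorphic and commutes with $\Phi$. The
centralizer of a non-zero element of $\slc$ is the line that it spans. Thus
$\xi_0=\Phi(S)$ for a meromorphic vector field $S\not\equiv0$. As the genus is at
least two, $S$ has a pole $p$. This must be a branch point, which already gives a
contradiction if $x$ is an immersion.

In the remaining case $N=S^3$, so $\nabla=d+a\Phi+\bar a\bar\Phi$ for a constant
$a\in\cn$. The $1$-form dual to $S$ has a zero at $p$. It can be written as
$d\zeta$ with $\zeta=z^m$, where $m\ge2$ and $z$ is a coordinate centred at $p$.
Then $\Phi=\xi_0\,d\zeta$, and for $z\ne0$ equation \eqref{eq:recursion} reads
$$\partial_\zeta\xi_k=-[\xi_0,a\xi_k+\xi_{k+1}],\qquad
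\partial_{\bar\zeta}\xi_k=-[\bar\xi_0,\bar a\xi_k+\xi_{k-1}].$$
It follows that each derivative
$\partial_\zeta^j\partial_{\bar\zeta}^l\xi_0$ is a polynomial in the $\xi_k$ and
$\bar\xi_k$, and is therefore bounded near $p$.

Suppose that the Taylor series of $\xi_0$ contains a monomial $z^u\bar z^v$ with
$m\nmid u$ or $m\nmid v$. Then one of these derivatives contains a monomial of
negative total degree, and its lowest homogeneous part makes it unbounded. So
$\xi_0$ is a power series in $\zeta$ and $\bar\zeta$. Consequently $\Phi$ and
$\alpha=x^{-1}dx$ are invariant under $z\mapsto\epsilon z$ with
$\epsilon=e^{2\pi i/m}$. The maps $x(z)$ and $x(\epsilon z)$ agree at $z=0$, so
they are equal. This contradicts the assumption that $x$ is simple.
\end{proof}

\begin{proposition}\label{prop:holonomy}
Under the assumptions of Lemma \ref{lemm:discrete} there is a $\lambda$ with
$|\lambda|=1$ such that the image of $\rho_\lambda$ is Zariski dense in $\SL$ and
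contains an element with transcendental trace.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemm:discrete} to each of the countably many finite unbranched
coverings of $M$. For all $\lambda$ on the unit circle outside a countable set,
no subgroup of finite index in $\pi_1(M)$ fixes a non-zero vector under
$\Ad\rho_\lambda$. For such $\lambda$ the closure of the image in $\SU$ cannot
have a point or a circle as its identity component. It is therefore all of $\SU$,
and the image is Zariski dense.

In particular there is a $\gamma\in\pi_1(M)$ for which the holomorphic function
$\lambda\mapsto\trace\rho_\lambda(\gamma)$ is not identically $2$. By Lemma
\ref{lemm:family} it takes the value $2$ at $\lambda_0$, so it is not constant.
Hence it has algebraic values at only countably many points.
\end{proof}

\section{The Complexification}

In this section we extend the connections $\nabla^\lambda$ from an algebraic
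surface to its complexification. We then show that such an extension restricts
their holonomy.

Let $x:M\to N$ be an algebraic immersion of constant mean curvature, with $M$
oriented but not necessarily closed. The complex Zariski closure $V$ of $x(M)$ is
an irreducible affine surface. Let $K$ be the field generated over $\cn$ by the
components of $x$ and $\nu$, regarded as analytic functions on $M$. On a dense open
set, $\nu$ is the normalized gradient of a polynomial, so $K$ is a finite extension
of $\cn(V)$.

Let $\hat X$ be the normalization of $V$ in $K$. Complex conjugation of functions
on $M$ gives a real structure $\sigma$ on $\hat X$. We keep the names $x$ and $\nu$
for the finite morphism $\hat X\to V$ and the rational map $\hat X\to\cn^3$ which
come with the construction. The pair $(x,\nu)$ is birational onto its image.

Let $X\subset\hat X$ be the Zariski open set on which $\hat X$ is smooth, $x$ is an
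immersion, and $\nu$, $x^*\theta$, $x^*\omega$ are regular. It is a smooth
irreducible quasi-projective surface, invariant under $\sigma$. We write $X^\sigma$
for its set of real points.

\begin{lemma}\label{lemm:extension}
The immersion $x$ lifts to a local diffeomorphism $j:M\to X^\sigma$. For
$|\lambda|=1$ the connection $\nabla^\lambda$ extends to a flat holomorphic
connection on $X$. Its holonomy $\rho:\pi_1(X)\to\SL$, based at a point of $j(M)$,
satisfies
$$\rho\circ j_*=\rho_\lambda,\qquad \rho\circ\sigma_*=\bar\rho .$$
\end{lemma}

\begin{proof}
Near a point of $M$ the maps $x$ and $\nu$ extend holomorphically to a bidisc $U$,
on which $x$ is an immersion. A regular function on $\hat X$ gives a meromorphic
function on $U$ which is integral over $\cn[V]$. It is locally bounded and hence
holomorphic. We obtain a holomorphic lift $j:U\to\hat X$, which is an immersion
because $x$ is. A normal surface is locally analytically irreducible, so $j$ is a
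local biholomorphism onto smooth points of $\hat X$, and these belong to $X$. The
local lifts agree on overlaps and map $M$ to real points.

On $X$ define $\alpha=x^*\theta$ and $*\alpha=-\nu\times\alpha$. These forms are
regular. By Lemma \ref{lemm:family}, the connection form of $\nabla^\lambda$ is the
pull-back by $j$ of
$$A=\omega+s\alpha+t\,{*\alpha}$$
with $s,t$ real. Thus $\sigma^*A=\bar A$. The curvature of $d+A$ is a holomorphic
$2$-form which vanishes on the totally real surface $j(M)$, so it vanishes on $X$.
\end{proof}

The same continuation argument shows that $\langle\nu,\nu\rangle=1$,
$\langle\nu,\alpha\rangle=0$ and \eqref{eq:cmc} hold on all of $X$. If $N=S^3$,
every component of $X^\sigma$ is therefore an immersed surface of constant mean
curvature $H$ with unit normal $\nu$.

An \emph{orbicurve} is a smooth complex algebraic curve with finitely many orbifold
points. For a representation $\rho$ into $\SL$ we denote by $P\rho$ the induced
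representation into $\PSL$. The next theorem was proved by Corlette and Simpson for
representations which are quasi-unipotent at infinity. That hypothesis was removed
by Loray, Pereira and Touzet.

\begin{theorem}\cite{Cor-Sim,Lor-Per-Tou}\label{theo:CS}
Let $X$ be a smooth irreducible complex quasi-projective variety and
$\rho:\pi_1(X)\to\SL$ a representation with Zariski dense image. Then at least one
of the following holds.
\begin{enumerate}
\item[i.] There are a morphism $f:X\to\mathcal C$ to an orbicurve and a
representation $\rho_0$ of its orbifold fundamental group such that
$P\rho=\rho_0\circ f_*$.
\item[ii.] The representation $\rho$ is rigid and all its traces are algebraic
numbers.
\end{enumerate}
\end{theorem}

We now take the real structure into account.

\begin{theorem}\label{theo:real}
Let $X$ be a smooth irreducible complex quasi-projective surface with a real
structure $\sigma$, and let $j:M\to X^\sigma$ be a continuous map from a manifold.
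Let $\rho:\pi_1(X)\to\SL$ be a representation, based at a point of $j(M)$, with
$\rho\circ\sigma_*=\bar\rho$. If $\rho\circ j_*$ has Zariski dense image, then all
traces of $\rho$ are algebraic.
\end{theorem}

\begin{proof}
Assume that some trace is transcendental. Then alternative i.\ of Theorem
\ref{theo:CS} holds. The fundamental group of $\mathcal C$ is not virtually
solvable, so $\mathcal C$ is hyperbolic and has a finite orbifold covering by an
ordinary smooth curve $C$.

Let $\Gamma$ be the preimage of $\pi_1(C)$ under $f_*$. The covering of $X$ given by
$\Gamma\cap\sigma_*\Gamma$ is finite, hence quasi-projective. The map $f$ lifts to a
morphism from this covering to $C$. The involution $\sigma$ lifts to a real structure
fixing the base point, and $j$ lifts to a map from a finite covering of $M$ into the
new real locus. Zariski density is inherited by subgroups of finite index. We may
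therefore assume that
$$f:X\to C,\qquad P\rho=\rho_0\circ f_*,$$
with $C$ a smooth curve. After replacing $C$ by its normalization in $\cn(X)$, we may
also assume that the general fibre $F$ of $f$ is smooth and irreducible.

The representation $P\rho$ is trivial on loops in $F$. Since
$\rho\circ\sigma_*=\bar\rho$, it is also trivial on loops in the algebraic curve
$\sigma(F)$. If $f$ were non-constant on $\sigma(F)$, the image of
$\pi_1(\sigma(F))$ would have finite index in $\pi_1(C)$. Then $\rho_0$ would have
finite image, which is false. Hence $\sigma$ maps general fibres of $f$ into fibres.

It follows that the subfield $\cn(C)$ of $\cn(X)$ is stable under
$h\mapsto\overline{h\circ\sigma}$. So the smooth compactification of $C$ has an
anti-holomorphic involution $\tau$ with
$$f\circ\sigma=\tau\circ f .$$
The connected set $f(j(M))$ consists of fixed points of $\tau$. The fixed points of
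$\tau$ in $C$ form a disjoint union of circles and intervals. Therefore the image of
$P\rho\circ j_*$ is cyclic, which contradicts its Zariski density.
\end{proof}

\section{The closed cases}

We can now answer the first question of Problem \ref{prob}, in all three model spaces.

\begin{theorem}\label{theo:closed}
Let $M$ be a closed surface and $x:M\to N$ an algebraic immersion of constant mean
curvature, where $N$ is $S^3$, $\rn^3$ or $H^3$. Then $\chi(M)\ge0$.
\end{theorem}

\begin{proof}
Passing to a double covering, we may assume that $M$ is oriented. Suppose that its
genus is at least two, and choose $\lambda$ as in Proposition \ref{prop:holonomy}. By
Lemma \ref{lemm:extension}, the representation $\rho_\lambda$ extends to a
representation of $\pi_1(X)$ which satisfies the assumptions of Theorem
\ref{theo:real}. All traces of $\rho_\lambda$ are then algebraic, contrary to the
choice of $\lambda$.
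\end{proof}

In particular, none of the closed surfaces of genus at least two constructed in
\cite{Law,Kar-Pin-Ste,Kap-Yan,Kap} is algebraic. By analyticity, no open part of them
is algebraic either.

\section{The singular case}

A real algebraic surface need not be the image of an immersion. In this section we let
$N=S^3$ and show that singularities do not lead to further topological types. We keep
the notation of Section 4. The forms $\theta$ and $\omega$ are now polynomial, and
$\hat X^\sigma$ is compact because $x$ is a finite morphism.

\begin{lemma}\label{lemm:finite}
The set $\hat X^\sigma\setminus X^\sigma$ is finite.
\end{lemma}

\begin{proof}
The set is semi-algebraic. If it is infinite, it contains an arc of an irreducible
curve $D\subset\hat X\setminus X$. At a general point $p$ of this arc both $\hat X$ and
$D$ are smooth. The restriction of $x$ to $D$ is an immersion at $p$, since $x$ is
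finite. Near $p$ the set $\hat X^\sigma$ is a real surface on which $\nu$ is bounded.
So $\nu$ has no pole along $D$ and is regular at $p$. It follows that $x$ fails to be
an immersion along $D$.

After moving $p$ along the arc, we can choose real analytic coordinates $(u,v)$ near
$p$ and $(y_1,y_2,y_3)$ near $x(p)$ such that $D=\{v=0\}$ and
$$x(u,v)=(u,\ v^m,\ v^m\,b(u,v)),\qquad m\ge2,$$
with $b$ analytic. The part $v>0$ is the graph of
$$g(y_1,y_2)=y_2\,b(y_1,y_2^{1/m}),\qquad y_2>0 .$$
This function is of class $C^{1,1/m}$ up to the line $y_2=0$ and vanishes there. It
solves the mean curvature equation, which is elliptic, of divergence form and has
analytic coefficients. Hence $g$ is smooth up to the boundary, and analytic up to the
boundary by \cite{Mor}.

This means that $b$ is a power series in $u$ and $v^m$. Then $x$ and $\nu$ are
holomorphic functions of $(u,v^m)$ on a complex neighbourhood of $p$. This is
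impossible, because $(x,\nu)$ is birational onto its image.
\end{proof}

\begin{theorem}\label{theo:local}
Let $x:M\to S^3$ be an algebraic immersion of constant mean curvature of any surface
$M$. Then $x(M)$ is contained in a round sphere or in a closed immersed torus of
constant mean curvature.
\end{theorem}

\begin{proof}
We may assume that $M$ is oriented. Let $M^\circ$ be the component of $X^\sigma$
containing $j(M)$, with the induced conformal structure. By Lemma \ref{lemm:finite} and
the local conic structure of semi-algebraic sets, $M^\circ$ has finitely many ends. Each
of them is an annulus along which $x$ tends to a point $q\in S^3$.

By the Crofton formula and B\'ezout's theorem, the area of $\{|x-q|<\varepsilon\}$ is
$O(\varepsilon^2)$. The logarithmic cut-off functions of $|x-q|$ therefore have Dirichlet
integrals tending to zero. So each end is conformally a punctured disc, and $M^\circ$ is
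the complement of a finite set in a closed Riemann surface $\hat M$.

The map $x$ extends continuously to $\hat M$ and has finite energy. It is thus a
continuous weak solution of \eqref{eq:cmc}, hence smooth, and $x:\hat M\to S^3$ is a
branched immersion. It is simple, since an identity $x(\epsilon z)=x(z)$ would imply
$\nu(\epsilon z)=\nu(z)$, whereas $(x,\nu)$ is injective on a dense open subset of
$M^\circ$.

Suppose that $\hat M$ has genus at least two, and choose $\lambda$ as in Proposition
\ref{prop:holonomy}. The map $\pi_1(M^\circ)\to\pi_1(\hat M)$ is surjective. So Theorem
\ref{theo:real}, applied to the inclusion of $M^\circ$ in $X^\sigma$, gives a
contradiction. Hence $\hat M$ is a sphere or a torus.

Write $\Phi=\varphi\,dz$ locally. The Hopf differential is a constant multiple of
$\langle\varphi_z,\nu\rangle\,dz^2$ and is holomorphic away from the branch points. At a
branch point we have $\varphi=z^k\varphi_0$ with $k\ge1$, where $\varphi_0$ is smooth and
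orthogonal to $\nu$. So the Hopf differential extends holomorphically and vanishes there.
If it vanishes identically, then $x(\hat M)$ lies in a round sphere. Otherwise $\hat M$
is a torus and the differential has no zeros, so there are no branch points.
\end{proof}

\section{The embedded case}

Finally we answer the second question of Problem \ref{prob}. We use the theorem of
Andrews and Li \cite{And-Li}, which extends Brendle's solution \cite{Bre} of the Lawson
conjecture.

\begin{theorem}\cite{And-Li}\label{theo:AL}
Every embedded torus of constant mean curvature in $S^3$ is invariant under the group of
rotations fixing some great circle pointwise.
\end{theorem}

The rotational tori are treated by continuing the profile curve to a region where its
angular coordinate becomes imaginary, that is, to a dual real form.

\begin{theorem}\label{theo:embedded}
A closed embedded surface of constant mean curvature in $S^3$ is algebraic if and only if
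it is a round sphere or congruent to a product $S^1(a)\times S^1(\sqrt{1-a^2})$.
\end{theorem}

\begin{proof}
The surfaces listed are clearly algebraic. Conversely, let $M$ be closed, embedded and
algebraic. It is orientable, so by Theorem \ref{theo:closed} it is a sphere or a torus. In
the first case the Hopf differential vanishes and $M$ is round. In the second case Theorem
\ref{theo:AL} shows that $M$ consists of the points
$$\bigl(\sqrt t\,e^{i\vartheta},\ \sqrt{1-t}\,e^{i\phi}\bigr),\qquad\vartheta\in\rn,$$
where $(t,\phi)$ runs through a profile curve. If $t$ is constant, then $M$ is a product.
Assume that it is not, and consider an arc on which $0<t<1$ and $\dot t\ne0$. Here the dot
denotes differentiation with respect to arc length.

Put $R=\sqrt t$. The principal curvature $\kappa$ along the orbits satisfies
$R^2\kappa^2=1-R^2-\dot R^2$, and the Codazzi equation is $d(R\kappa)/dR=2H-\kappa$. Hence
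$\kappa=H+B/t$ for a constant $B$, and $B\neq0$ since $M$ is not totally umbilic. With
$$q(t)=t(1-t)-(Ht+B)^2$$
we obtain $\dot t^2=4q(t)$ and
\begin{equation}\label{eq:profile}
d\phi=\pm\frac{(Ht+B)\,dt}{2(1-t)\sqrt{t\,q(t)}} .
\end{equation}
We have $q(0)<0$ and $q(1)\le0$, while $q$ is positive on our arc. So $q$ has two roots
$0<t_1<t_2\le1$.

Restricting an equation of $M$ to a general value of $\vartheta$, we see that $e^{i\phi}$
is an algebraic function of $t$. Continue it along a loop in the $t$-plane which encloses
$[0,t_1]$ but not $t_2$ or $1$. The square root in \eqref{eq:profile} returns to its initial
value, and $\phi$ changes by
$$\pm i\int_0^{t_1}\frac{(Ht+B)\,dt}{(1-t)\sqrt{-t\,q(t)}} .$$
On $(0,t_1)$ we have $(Ht+B)^2>t(1-t)>0$. The integrand therefore has constant sign, and the
integral is not zero. Each turn around the loop multiplies $e^{i\phi}$ by the same positive
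number different from $1$. So $e^{i\phi}$ has infinitely many branches and is not algebraic,
a contradiction.
\end{proof}

\begin{corollary}
Up to congruence, the equator and the Clifford torus are the only closed embedded algebraic
minimal surfaces in $S^3$. Equivalently, an algebraic minimal cone of dimension three in
$\rn^4$ which is smooth away from the origin is a hyperplane or is congruent to
$$y_1^2+y_2^2=y_3^2+y_4^2 .$$
\end{corollary}

\begin{proof}
These are the minimal surfaces among those of Theorem \ref{theo:embedded}. The link of a cone
as in the statement is connected, because any two closed minimal surfaces in $S^3$ intersect.
\end{proof}

\end{document}
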